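\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}} \newcommand\QQ{\mathbb{Q}} \newcommand\OO{\mathcal{O}}
\DeclareMathOperator\Aut{Aut} \DeclareMathOperator\Bir{Bir} \DeclareMathOperator\Nef{Nef}
\DeclareMathOperator\Pic{Pic} \DeclareMathOperator\vol{vol} \DeclareMathOperator\mult{mult}

\begin{document}

\title[The cone conjecture for Calabi--Yau threefolds]{On the cone conjecture for Calabi--Yau threefolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Calabi--Yau threefold in characteristic $p>5$. We prove that every extremal ray of the nef cone on which $c_2(X)$ is positive is rational and semiample. We deduce the Morrison--Kawamata cone conjecture for $X$, provided that the non-big nef classes $D$ with $c_2\cdot D\le 0$ define generically smooth fibrations. In particular, the nef cone is rational polyhedral if $c_2(X)$ is strictly positive. No lifting to characteristic zero is assumed.
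\end{abstract}

\maketitle

\section{Introduction}

The following conjecture is due to Morrison \cite{Mo93} and Kawamata \cite{Ka97}.

\begin{conjecture}[Cone conjecture]\label{conj}
Let $X$ be a smooth projective variety with torsion canonical class over an algebraically closed field. Then $\Aut(X)$ acts on $\Nef(X)\cap\mathrm{Eff}(X)$ with a rational polyhedral fundamental domain.
\end{conjecture}

In odd characteristic, this was proved for K3 surfaces by Lieblich--Maulik \cite{LM18} and for Enriques surfaces by Wang \cite{Wa19}. Brandhorst--Martin--Schnieders \cite{BMS26} treated Enriques surfaces in every characteristic, and Prendergast-Smith \cite{PS12} treated abelian varieties. For Calabi--Yau threefolds the conjecture is listed as open even over the complex numbers \cite{Xu26}. Its first prediction is that the nef cone is rational polyhedral when $c_2$ is strictly positive on it; see \cite{Wi97,OP98}.

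Here we study threefolds in characteristic $p>5$. A \emph{Calabi--Yau threefold} is a smooth projective threefold with torsion canonical class. A real divisor class is \emph{semiample} if it is a non-negative combination of classes of semiample divisors. Our main result is

\begin{theorem}\label{cone}
Let $X$ be a Calabi--Yau threefold over an algebraically closed field of characteristic $p>5$. Assume that
\begin{itemize}
\item[(H)] every nonzero nef class $D$ with $D^3=0$ and $c_2(X)\cdot D\le 0$ is the pullback of an ample class under a fibration with smooth generic fibre.
\end{itemize}
Then every nef class on $X$ is semiample, and Conjecture \ref{conj} holds for $X$.
\end{theorem}

It follows that $\Aut(X)/\Aut^0(X)$ is finitely presented and that $X$ has finitely many contractions up to automorphisms (Corollary \ref{finite}). When (H) is vacuous, we obtain the prediction mentioned above.

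\begin{corollary}\label{positive}
Let $X$ be a Calabi--Yau threefold in characteristic $p>5$ such that $c_2(X)\cdot D>0$ for every nonzero nef class $D$ with $D^3=0$. Then $\Nef(X)$ is spanned by finitely many semiample divisors.
\end{corollary}

The main step needs no hypothesis on $X$. Note that the ray is not assumed to be rational.

\begin{theorem}\label{rays}
Let $X$ be a Calabi--Yau threefold in characteristic $p>5$. Every extremal ray of $\Nef(X)$ on which $c_2(X)$ is positive is spanned by a semiample divisor.
\end{theorem}

\begin{remark}
We do not prove Conjecture \ref{conj} for all threefolds. Our method gives no sections for non-big nef classes with $c_2\cdot D\le 0$, and (H) can fail, for instance on products and on quotients of abelian threefolds. On the other hand, nothing is assumed about fibrations over curves whose fibre $F$ has $c_2\cdot F>0$; their general fibres may be singular.
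\end{remark}

The use of Riemann--Roch and $c_2$ on the boundary of the nef cone goes back to Wilson and Oguiso \cite{Wi94,Og93}; see \cite{Du26} for recent work on nef line bundles in positive characteristic. We apply Riemann--Roch to one-sided Diophantine approximations of a real nef class. These have more sections than their volume suggests, which bounds their Seshadri constants. In characteristic zero one would now differentiate in families, as in \cite{EKL95,HK03} or, for Calabi--Yau varieties, \cite{KXu26}. That argument relies on generic smoothness, and we replace it by the cone theorem and adjunction. The passage from semiampleness to a fundamental domain builds on \cite{Ka97,Lo14,LZ25}.

Section \ref{sec2} collects preliminaries. Section \ref{sec3} constructs curves and surfaces of bounded degree. We prove Theorem \ref{rays} in Section \ref{sec4}, and Theorem \ref{cone} and its corollaries in Section \ref{sec5}.

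\medskip\noindent{\bf Conventions.} The ground field $k$ is algebraically closed of characteristic $p>5$. Our statements are insensitive to extending $k$, so we take it uncountable. Throughout, $X$ is a Calabi--Yau threefold, $c_2=c_2(X)$, and $A$ is a very ample divisor. A \emph{class} is an element of $N^1(X)=N^1(X)_{\RR}$. Curves and surfaces are integral. A \emph{contraction} is a morphism $f\colon X\to B$ onto a projective variety with $f_*\OO_X=\OO_B$, and it is a \emph{fibration} if $0<\dim B<3$.

\section{Preliminaries}\label{sec2}

Riemann--Roch reads $\chi(M)=M^3/6+c_2\cdot M/12$. We use freely Fujita vanishing, Fujita approximation, and the following facts, valid in every characteristic.
\begin{itemize}
\item (Hodge index) The form $(u,v)\mapsto u\cdot v\cdot L$ has signature $(1,\rho-1)$ for $L$ ample, and at most one positive eigenvalue for $L$ nef.
\item (Khovanskii--Teissier) $\vol(N)\le (N\cdot L^2)^3/(L^3)^2$ for $L$ ample and $N$ pseudoeffective.
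\item (Siu) If $P,Q$ are nef and $P^3>3P^2\cdot Q$, then $P-Q$ is big.
\end{itemize}

\begin{theorem}\label{mmp}
Let $(Y,B)$ be a projective $\QQ$-factorial klt pair of dimension three.
\begin{enumerate}
\item Every $(K_Y+B)$-negative extremal ray is spanned by a curve $C$ with $(K_Y+B)\cdot C\ge -6$. It can be contracted, the classes orthogonal to it descend, and flips exist \cite{Bi16,BW17}.
\item For a birational morphism $Y\to Z$, there is a minimal model of $(Y,B)$ over $Z$ \cite{Bi16}. If $K_Y+B$ is numerically effective in the sense of being equivalent to an effective divisor, every $(K_Y+B)$-MMP terminates \cite{Wal18}.
\item In a rational polytope of klt boundaries, those $B$ with $K_Y+B$ nef form a rational polytope \cite[Proposition 3.8]{Bi16}.
\item If $B$ is rational and $K_Y+B$ is nef with $\kappa(K_Y+B)\ge1$, then $K_Y+B$ is semiample \cite{Bi16,Wal17,DW19}.
\item A flop of a smooth threefold is smooth \cite{Ta23}.
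\end{enumerate}
\end{theorem}

The next lemma is Shokurov's polytope argument.

\begin{lemma}\label{poly}
Let $\Pi\subset N^1(X)$ be spanned by finitely many effective divisors of positive Iitaka dimension.
\begin{enumerate}
\item $\Pi\cap\Nef(X)$ is spanned by finitely many semiample divisors.
\item There are finitely many birational contractions $X\dashrightarrow X_j$ such that every class in $\Pi$ has one of them as a minimal model.
\end{enumerate}
In particular, a big nef class is semiample, and $\Nef(X)$ is rational polyhedral near it.
\end{lemma}

\begin{proof}
Small multiples of the generators span a polytope $P$ of klt boundaries, so (1) follows from Theorem \ref{mmp} (3) and (4).

For (2) we show that finitely many outcomes of the MMP suffice. We use induction on the dimension of a subpolytope, again called $P$, and allow $X$ to be replaced by the result of MMP steps common to all members of $P$. By compactness, we may work near one point $\Delta_0\in P$. After running its MMP and shrinking $P$, we have $K+\Delta_0\equiv\sum r_jN_j$, with $N_j$ base point free and $r_j\ge\alpha>0$. The $N_j$ stay free under $(K+\Delta_0)$-trivial steps.

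Let $\Delta=(1-s)\Delta_0+s\Delta'$, where $\Delta'\in P$ and $s<\alpha/(\alpha+6)$ is fixed. Theorem \ref{mmp} (1), applied to $\Delta'$, shows inductively that every step of a $(K+\Delta)$-MMP is $(K+\Delta_0)$-trivial. This MMP therefore serves for the whole segment $(\Delta_0,\Delta]$. We conclude by induction, applied to the faces of $(1-s)\Delta_0+sP$.
\end{proof}

\begin{lemma}\label{length}
Let $Y$ be a smooth projective threefold and $\Delta$ an effective $\RR$-divisor. Let $E$ be a Cartier divisor with $E\cdot C\le0$ for every curve $C$ in the non-klt locus of $(Y,\Delta)$. If $K_Y+\Delta+aE$ is nef for some $a\ge6$, then $K_Y+\Delta+6E$ is nef.
\end{lemma}

\begin{proof}
On a log resolution, give the exceptional divisors the coefficient $1-\eta$, and truncate the coefficients of $\Delta$ at $1-\eta$, where $0<\eta\ll1$. Let $g\colon(Y',B)\to Y$ be a minimal model of this pair over $Y$. By the negativity lemma,
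\[ g^*(K_Y+\Delta)=K_{Y'}+B+G, \]
where $G\ge0$ lies over the non-klt locus.

Suppose that $g^*(K_Y+\Delta+6E)$ is negative on an extremal ray $\ell$. The hypothesis gives $g^*E\cdot\ell>0$. If a component of $G$ were negative on $\ell$, then $\ell$ would lie in the closed cone spanned by the curves on that component, where $g^*E\le0$. Hence $G\cdot\ell\ge0$, and $\ell$ is $(K_{Y'}+B)$-negative. The curve $C$ of Theorem \ref{mmp} (1) now has $g^*(K_Y+\Delta+6E)\cdot C\ge-6+6=0$, a contradiction.
\end{proof}

\begin{lemma}\label{htwo}
Let $S\in|A|$ be smooth, let $D$ be a class with $D|_S$ nef and big, and let $\mathcal B\subset N^1(X)$ be bounded. Then $h^2(X,M)$ is uniformly bounded for the line bundles $M\equiv tD+N+w$ with $t\gg0$, $N|_S$ nef and $w\in\mathcal B$.
\end{lemma}

\begin{proof}
We have $h^2(X,M)\le\sum_{i\ge1}h^1(S,M+iA)$. By Fujita vanishing on $S$, only a bounded range of $i$ contributes. The curves on $S$ orthogonal to $D$ are finitely many and negative definite. So there is an effective divisor $E$ supported on them with $D|_S-\epsilon E$ ample for small $\epsilon$. For a fixed large $b$ and all $t\ge b/\epsilon$, Fujita vanishing gives $H^1(S,M+iA-bE)=0$. Hence $h^1(S,M+iA)\le h^1(bE,M+iA)$. This is bounded, because the degrees on the components of $E$ are bounded below.
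\end{proof}

\begin{lemma}\label{dio}
Fix a decomposition $N^1(X)=\RR D\oplus\RR A\oplus Y$, a norm on $Y$, and $\delta,\theta>0$. There is a constant $K$ such that, for every large $\tau$, there is an integral class $M=tD+xA+y$ with
\[ |y|\le\delta,\qquad 0<t\le K\tau,\qquad -\theta/t\le x\le K/\tau. \]
Moreover, these classes can be chosen so that $t\to\infty$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
If infinitely many integral classes have $x=0$ and $|y|\le\delta$, we use those. Otherwise we shrink $\delta$ until $0$ is the only one. Then $t\to\infty$ is automatic for nonzero integral classes with $t\ge0$, $|y|\le\delta$ and $x\to0$.

By Minkowski's theorem there is $K_0$ such that, for each $\tau$, some nonzero integral class has $|t|\le\tau$, $|y|\le\delta/2$ and $|x|\le K_0/\tau$. Choose such a class $M_1$ with $|x_1|$ minimal and $t_1\ge0$. If $x_1\ge-\theta/\tau$, take $M=M_1$. If not, Minkowski's theorem gives $M_2\neq0$ with $0\le t_2\le K_0\tau/\theta$, $|y_2|\le\delta/2$ and $|x_2|\le\theta/\tau<|x_1|$. Minimality forces $t_2>\tau$. So $M=M_2-M_1$ has $t>0$ and $0<x\le2K_0/\tau$.
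\end{proof}

\section{Curves and surfaces of bounded degree}\label{sec3}

We call a curve or surface in $X$ \emph{moving} if it belongs to an irreducible family of integral subschemes that dominates $X$. There are countably many maximal families, so every curve or surface through a very general point is moving. The very general points of such a subvariety are again very general in $X$.

A moving curve has non-negative degree on every effective divisor. If $\Sigma$ is a moving surface, then $\Sigma^2$ is an effective curve class. Moreover, a multiple of $\Sigma$ is numerically equivalent to a divisor with $h^0\ge2$. Indeed, for a curve $T$ of deformations of $\Sigma$ and $r\gg0$, the map $T^r\to\Pic_X$ has positive-dimensional fibres.

For a surface $\Sigma\subset X$, let $\widetilde\Sigma$ be the minimal resolution of its normalization. Adjunction gives
\begin{equation}\label{adj}
K_{\widetilde\Sigma}\equiv\Sigma|_{\widetilde\Sigma}-Z,
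\end{equation}
with $Z\ge0$ supported over the singular locus. Suppose that $\Sigma$ has multiplicity $\mu$ along a curve $C$. At the generic point of $C$, the conductor is contained in that of the first blow-up, which is $\mathfrak m_C^{\mu-1}$. Therefore every curve of $\widetilde\Sigma$ dominating $C$ has coefficient at least $\mu-1$ in $Z$, and
\begin{equation}\label{cond}
L\cdot Z\ge\mu(\mu-1)\,L\cdot C\qquad\text{for $L$ nef.}
\end{equation}

We write $\varepsilon(L,x)$ for the Seshadri constant.

\begin{lemma}\label{curve}
Let $\Delta$ be an ample effective $\QQ$-divisor with $\mult_x\Delta\ge m>5\varepsilon(\Delta,x)$. Then $\mult_C\Delta\ge m/10$ for some curve $C\ni x$.
\end{lemma}

\begin{proof}
Rescale so that $m=10$. If there is no such curve, then $(X,\Delta)$ is klt in a punctured neighbourhood of $x$. Let $\sigma\colon Y\to X$ be the blow-up of $x$, with exceptional divisor $E$, and put $\Delta'=\sigma^*\Delta-10E\ge0$. Then $K_Y+\Delta'\equiv\sigma^*\Delta-8E$, and each curve in the non-klt locus lies in $E$ or misses $E$. By Lemma \ref{length}, $\sigma^*\Delta-2E$ is nef. This contradicts $\varepsilon(\Delta,x)<2$.
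\end{proof}

\begin{proposition}\label{excess}
For every $\eta>0$ there is $R$ with the following property. Let $L$ be an ample class and $M$ a line bundle such that
\[ L^3>R,\qquad M\cdot L^2<(1+\eta)L^3,\qquad h^0(M)>(1+2\eta)^3L^3/6. \]
Then there is a moving curve $C$ with $L\cdot C\le R$, or a moving surface $\Sigma$ with $L^2\cdot\Sigma\le R$.
\end{proposition}

\begin{proof}
The hypotheses are open, so we may assume that $L$ is rational. Put $V=L^3$.

\emph{Step 1. There is $r=r(\eta)\ge1$ such that, at every point $x$, we have $\varepsilon(L,x)\le r$, and some effective $\Delta\equiv L$ has $\mult_x\Delta\ge V^{1/2}/r$.}

Let $\nu$ send a local section at $x$ to the exponent of its lowest monomial in the graded lexicographic order. The Okounkov body $P\subset\RR^3_{\ge0}$ of $L$ for $\nu$ has volume $V/6$ \cite{KK12}. Suppose that its interior contains a translate of $[0,1/\eta]^3$. For large divisible $j$, the set $\nu(H^0(j\eta L))$ then contains a translate of $\{0,\dots,j-1\}^3$, by \cite[Theorem 1.6]{KK12}. The products $s^ju$, with $s\in H^0(M)$ and $u\in H^0(j\eta L)$, thus take at least $j^3h^0(M)$ values. Hence
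\[ 6h^0(M)\le\vol(M+\eta L)\le(1+2\eta)^3V, \]
a contradiction. So the interior of $P$ contains no such cube.

Now $P$ contains the standard simplex of size $\varepsilon(L,x)$, which bounds $\varepsilon(L,x)$. Also $P\subset[0,m]^3$, where $m$ is the supremum of the multiplicities at $x$. The inradius of a convex body is at least its volume divided by its surface area. Therefore $V/(36m^2)\le1/\eta$, which proves Step 1.

\emph{Step 2.} Take $x$ very general, $\Delta$ as in Step 1, and $V$ large. Lemma \ref{curve} gives a curve $C\ni x$ with $\mu:=\mult_C\Delta\ge V^{1/2}/(10r)$. Let $N=\sum a_i\Sigma_i$ be the part of $\Delta$ whose components contain $C$. The curve $C$ and the surfaces $\Sigma_i$ are moving.

Suppose first that some $\Sigma=\Sigma_i$ has coefficient $a>2r$. Through a very general point $y\in\Sigma$ there is a curve $\Gamma$ with $L\cdot\Gamma<2re$, where $e=\mult_y\Gamma$. As $\Gamma$ is moving, $\Sigma\cdot\Gamma\le L\cdot\Gamma/a<e$. Hence $\Gamma\subset\Sigma$. On $\widetilde\Sigma$, the genus formula, \eqref{adj} and the Hodge index theorem give
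\[ e(e-1)\le\Gamma^2+K_{\widetilde\Sigma}\cdot\Gamma+2\le\frac{4r^2e^2}{L^2\cdot\Sigma}+e+2. \]
So either $L^2\cdot\Sigma\le8r^2$, or $e\le4$ and $L\cdot\Gamma\le8r$.

Suppose now that all $a_i\le2r$. If $K_{\widetilde\Sigma_i}\cdot L<-4L^2\cdot\Sigma_i$ for some $i$, then bend and break \cite{MM86} covers $\Sigma_i$ by rational curves of $L$-degree less than $1$, and we are done. Otherwise put $\mu_i=\mult_C\Sigma_i$ and $d=L\cdot C$. By \eqref{adj} and \eqref{cond},
\[ \Sigma_i^2\cdot L\ge\mu_i(\mu_i-1)d-4L^2\cdot\Sigma_i,\qquad \Sigma_i\cdot\Sigma_j\cdot L\ge\mu_i\mu_jd\quad(i\ne j). \]
Summing these and using the Hodge index theorem, we get
\[ (\mu^2-2r\mu)d-8rV\le N^2\cdot L\le(N\cdot L^2)^2/V\le V. \]
For large $V$ this gives $d\le200r^2(1+8r)$.
\end{proof}

\begin{proposition}\label{two}
For every $r\ge1$ there is $R$ with the following property. Let $L$ be an ample class with $L^3>R$, and suppose that two moving curves with different numerical classes have $L$-degree less than $r$. Then there is a moving surface $\Sigma$ with $L^2\cdot\Sigma\le R$.
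\end{proposition}

\begin{proof}
We may assume that $L$ is rational. A member of each of the two families passes through every very general point $x$, so $\varepsilon(L,x)\le r$. Counting sections gives an effective $\Delta\equiv L$ with $\mult_x\Delta\ge(L^3)^{1/3}/2$. By Lemma \ref{curve}, there is a curve $C\ni x$ with $m:=\mult_C\Delta\ge(L^3)^{1/3}/20$. We take $R$ so large that $m\ge6r$.

One of the two families has class different from that of $C$. For very general $y\in C$, let $\Gamma_y\ni y$ be a member of it. As $L\cdot\Gamma_y<m$, the curve $\Gamma_y$ lies in the support of $\Delta$. Some component $\Sigma$ contains infinitely many $\Gamma_y$; it then contains $C$, and so it is moving. Write $\Delta=a\Sigma+\Delta'$, where $\Sigma$ is not a component of $\Delta'$, and put $\mu=\mult_C\Sigma$.

Suppose that $a\ge r$. Let $\Gamma,\Gamma'$ be members of the two families through a very general point of $\Sigma$. Both lie in $\Sigma$, since their intersection numbers with $\Sigma$ are less than $r/a\le1$. On $\widetilde\Sigma$ they are nef, distinct and meet, so $(\Gamma+\Gamma')^2\ge2$. The Hodge index theorem gives $L^2\cdot\Sigma\le2r^2$.

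Suppose that $a<r$. Choose $\Gamma=\Gamma_y\subset\Sigma$ lying neither in $\Delta'$ nor in the singular locus of $\Sigma$. We may also assume that each point of $\widetilde\Sigma$ over $y$ lies on a curve dominating $C$, so that $Z\cdot\Gamma\ge\mu-1$. From $r>a\Sigma\cdot\Gamma+\Delta'\cdot\Gamma\ge a\Sigma\cdot\Gamma+m-a\mu$ we obtain
\[ K_{\widetilde\Sigma}\cdot\Gamma\le\Sigma\cdot\Gamma-\mu+1\le(r-m)/a+1\le-4. \]
Hence $\Gamma^2\ge2$ on $\widetilde\Sigma$, and $L^2\cdot\Sigma\le r^2$ by the Hodge index theorem.
\end{proof}

\section{Semiampleness of extremal rays}\label{sec4}

Up to the end of Proposition \ref{notextremal}, let $D$ be a nef class with
\[ D^3=0,\qquad D^2\ne0,\qquad c_2\cdot D>0. \]
Scale $D$ so that $D^2\cdot A=1$, and put $c=c_2\cdot D/12$. We have $N^1(X)=\RR D\oplus\RR A\oplus Y$ with $Y=\{y\mid D^2\cdot y=D\cdot A\cdot y=0\}$. Fix $\delta>0$ such that $D\cdot y^2\ge-c$ for $|y|\le\delta$. Let $M\equiv tD+xA+y$ be a line bundle with $t\gg0$, $|x|\le1$ and $|y|\le\delta$. Then $M^3\ge3t^2x-3ct-O(1)$, so Riemann--Roch and Lemma \ref{htwo} give
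\begin{equation}\label{rr}
h^0(M)\ge(tx+c)\,t/2-O(1).
\end{equation}
We say that $D^2$ is \emph{rational} if it is proportional to a rational curve class.

\begin{lemma}\label{rational}
If $D$ has degree zero on a moving curve, then $D^2$ is rational. If $D^2$ is rational, then $D$ is semiample.
\end{lemma}

\begin{proof}
By Siu's inequality, $D+\epsilon v$ is big whenever $D^2\cdot v>0$ and $\epsilon>0$ is small. A moving curve with $D\cdot C=0$ is therefore non-negative on this half-space, and so is proportional to $D^2$.

If $D^2$ is rational, the smallest rational subspace containing $D$ lies in $\{x=0\}$. By Kronecker's theorem, $D$ is a positive combination of finitely many integral classes in this subspace with $|y|\le\delta$ and $t$ arbitrarily large. They have $h^0\ge2$ by \eqref{rr}, and Lemma \ref{poly} applies.
\end{proof}

\begin{proposition}\label{surface}
If $D^2$ is not rational, there is a moving surface $\Sigma$ with $D^2\cdot\Sigma=0$.
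\end{proposition}

\begin{proof}
Suppose not. A moving surface has $\Sigma^2\cdot A\ge0$. Since $D^2\cdot A>0$, the Hodge index theorem shows that moving surfaces with $D\cdot A\cdot\Sigma$ bounded lie in finitely many classes. Consequently,
\begin{equation}\label{gap}
\text{no sequence of moving surfaces has $D\cdot A\cdot\Sigma$ bounded and $D^2\cdot\Sigma\to0$.}
\end{equation}
Put $L_\tau=\tau D+A/\tau$. By \eqref{gap}, the least $L_\tau$-degree of a moving surface tends to infinity with $\tau$.

\emph{We claim that there is $r$ such that, for every large $\tau$, some moving curve $C_\tau$ has $L_\tau\cdot C_\tau<r$.}

Take $M$ from Lemma \ref{dio} with $\theta=c/2$. By \eqref{rr} we have $h^0(M)\ge2$, so a member of $|M|$ contains a moving surface. Hence $x=D^2\cdot M>0$. Put $u=tx\le K^2$ and $L=tD+xA$. As $\tau\to\infty$,
\[ L^3=(3+o(1))\,ut,\qquad M\cdot L^2=L^3+x^2\,y\cdot A^2=(1+o(1))\,L^3. \]

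Suppose that $u\ge c/100$. Then $t/\tau$ and $x\tau$ are bounded above and away from zero, so $L$ and $L_\tau$ are comparable. By \eqref{rr}, $6h^0(M)/L^3\ge1+c/K^2-o(1)$. Proposition \ref{excess} gives the curve, as surfaces of bounded degree are excluded.

Suppose that $u<c/100$. Resolve the map given by $|M|$, and let $H$ be the free part. The image has degree $e\ge h^0(M)-3\ge ct/3$. It is not a threefold, because $H^3\le\vol(M)\le(3+o(1))\,ut<e$. If it is a curve, then $H$ is numerically $e$ times a fibre. So some moving surface has $D\cdot A\cdot\Sigma\le D\cdot A\cdot M/e=O(1)$ and $D^2\cdot\Sigma\le x/e$, which \eqref{gap} excludes for large $\tau$. Thus the image is a surface, and $H^2$ is numerically $e$ times a general fibre. A component $C$ of a fibre through a very general point satisfies
\[ L\cdot C\le\frac{H^2\cdot L}{e}\le\frac{(M\cdot L^2)^2}{e\,L^3}=O(u). \]
Hence $D\cdot C=O(x)=O(1/\tau)$ and $A\cdot C=O(t)=O(\tau)$. This proves the claim.

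If the class of $C_{2^j}$ were eventually constant, it would be orthogonal to $D$, contrary to Lemma \ref{rational}. So for infinitely many $\tau=2^j$, the curves $C_\tau$ and $C_{2\tau}$ have different classes. Both have $L_\tau$-degree less than $2r$, while $L_\tau^3\ge3\tau$. Proposition \ref{two} now gives moving surfaces of bounded $L_\tau$-degree, a contradiction.
\end{proof}

Consider the flop of an extremal ray orthogonal to a nef class $D$. The new threefold is Calabi--Yau by Theorem \ref{mmp} (5). As $D$ comes from the common contraction, it stays nef and the linear form $D^2$ is unchanged. So is $c_2\cdot D$: for a line bundle $N$ on the contraction, the Euler characteristics of the two pullbacks of $mN$ differ by a constant.

\begin{proposition}\label{notextremal}
If $D^2$ is not rational, then $D$ does not span an extremal ray of $\Nef(X)$.
\end{proposition}

\begin{proof}
By Proposition \ref{surface}, there is a linear system $|H|$ of positive dimension, without fixed components, such that $D^2\cdot H=0$. The class $H^2$ is effective. The Hodge index theorem for $D$ therefore gives $D\cdot H^2=0$, and shows that $D\cdot H$ is a positive multiple of $D^2$. In particular, all base curves of $|H|$ are $D$-trivial.

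So the $H$-MMP is a sequence $X\dashrightarrow X^+$ of $D$-trivial flops, and $H$ defines a fibration $f\colon X^+\to B$. If $B$ were a surface, the fibres would be $D$-trivial moving curves, contrary to Lemma \ref{rational}. Thus $B$ is a curve, and a fibre $F$ satisfies $D\cdot F=\lambda D^2$ with $\lambda>0$.

We will show that $D-\epsilon F$ is nef on $X^+$ for some $\epsilon>0$. Then all $D$-trivial curves on $X^+$ are $H$-trivial. This leaves no room for a last flopped curve, so $X^+=X$ and the proposition follows. From now on we work on $X^+$, with a very ample divisor again called $A$. We let $\epsilon$ and $s$ run through rational numbers. The auxiliary divisors and blow-ups below are then countably many, and we take $S\in|A|$ very general with respect to them.

\emph{Step 1. $(D-\epsilon F)|_S$ is nef for small $\epsilon$.} As $D|_S$ is nef and big, it suffices to show that each curve $\Gamma\subset S$ with $D\cdot\Gamma=0$ has $F\cdot\Gamma=0$. Suppose that $F\cdot\Gamma>0$.

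Fix $0<\epsilon_0<1/(2\lambda)$. By Siu's inequality, there are effective divisors $\Delta_s\equiv D+sA-\epsilon_0F$ for all small $s>0$. We have $\Delta_s\cdot\Gamma\to-\epsilon_0F\cdot\Gamma<0$. By the choice of $S$, the curve $\Gamma$ is the support of $E\cap S$ for exactly one prime divisor $E$ among the components of the $\Delta_s$. The coefficient of $E$ in $\Delta_s$ is then at least some $b>0$ for all small $s$. Thus $E$ dominates $B$, and $D-bE$ is pseudoeffective.

Let $T$ be a resolution of a very general fibre. Then $D|_T$ is nef and nonzero, with square zero. It is orthogonal to $E|_T$ and to both parts of the Zariski decomposition $(D-bE)|_T=P+N$. Hence $P=\alpha D|_T$, and $(1-\alpha)D|_T\equiv bE|_T+N$ is effective and nonzero. The components of this divisor span a rational subspace of $(D|_T)^\perp$ whose radical is $\RR D|_T$. So $D|_T$ is proportional to a rational class, and hence so is $D\cdot F=\lambda D^2$. This is a contradiction.

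\emph{Step 2. $Q=D-\epsilon F$ is nef,} for $\epsilon\le\epsilon_0$ as in Step 1. The class $Q$ is not big, and we have $Q^3=0$ and $Q^2\cdot A>0$. The restriction $(Q+sA)|_S$ is ample. So $h^2$ vanishes for large multiples of rational classes near $Q+sA$, as in the proof of Lemma \ref{htwo}. Therefore
\begin{equation}\label{lower}
\vol(Q+sA)\ge(Q+sA)^3=3s\,Q^2\cdot A+O(s^2).
\end{equation}

Suppose that $Q\cdot C<0$ for some curve $C$. Then there is $\mu>0$ such that, for small $s$, every effective $\Delta\equiv Q+sA$ has $\mult_C\Delta\ge\mu$. To see this, take a smooth model containing the divisor $G$ obtained by blowing up the generic point of $C$. Then intersect the effective divisor $\Delta-(\mult_C\Delta)G$ there with a curve that moves in $G$ and dominates $C$.

Choose Fujita approximations $\pi^*(Q+sA)\equiv P_s+N_s$ with $P_s$ ample and $P_s^3\ge\vol(Q+sA)-s^2$. Since $Q$ is not big, Siu's inequality gives $P_s^3\le3s\,P_s^2\cdot\pi^*A$. Let $\sigma$ be the blow-up of $S$ at a point of $C\cap S$, with exceptional curve $E$. The multiplicity bound gives
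\[ P_s^2\cdot\pi^*A\le\vol\bigl(\sigma^*(Q+sA)|_S-\mu E\bigr). \]
At $s=0$ the right side is smaller than $Q^2\cdot A$. Otherwise, by the Hodge index theorem, the positive part of $\sigma^*Q|_S-\mu E$ would be $\sigma^*Q|_S$. This contradicts \eqref{lower} for small $s$.
\end{proof}

We turn to numerical dimension one.

\begin{proposition}\label{one}
A nef class $D$ with $D^2=0$ and $c_2\cdot D>0$ is semiample.
\end{proposition}

\begin{proof}
By Lemma \ref{poly}, it suffices to show that $D$ is proportional to a divisor with $h^0\ge2$. By the Hodge index theorem, this holds if some moving surface has $D\cdot A\cdot\Sigma=0$. Assume that there is no such surface.

For large $t$, choose a line bundle $M$ such that $M-tD$ lies in a fixed bounded set of sufficiently ample classes. Fujita vanishing gives $h^0(M)=M^3/6+c_2\cdot M/12$, and both terms have exact order $t$. Apply Proposition \ref{excess} with $L=M$. Subvarieties of bounded $M$-degree lie in a finite set of classes independent of $t$. Letting $t\to\infty$, we obtain a moving curve $C$ with $D\cdot C=0$.

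The nef reduction of $D$ \cite[Theorem 2.9]{CTX15} is a proper morphism on an open subset of $X$. The class $D$ is trivial on its very general fibres, and it contracts the $D$-trivial curves through very general points. By our assumption, its fibres are curves. Pulling back a very ample system from the base gives a system $|H|$ without fixed components, whose base locus misses a very general fibre $C$, and with $H\cdot C=0$.

Flop $D$-trivial $H$-negative extremal rays until none is left, and call the result $X^+$. The remaining $H$-negative curves are finitely many and have positive $D$-degree. So $D+\epsilon H$ is nef on $X^+$ for small $\epsilon>0$. It is trivial on $C$, has nonzero square, and is positive on $c_2(X^+)$. By Lemma \ref{rational}, it is semiample. These classes all define the same fibration $f\colon X^+\to B$ onto a normal surface. Hence $D=f^*D_B$, with $D_B$ nef and $D_B^2=0$.

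Let $N$ be an ample divisor on $B$, and let $\omega=\omega_{X^+}$. The sheaf $f_*\omega$ has rank one. It has non-positive degree with respect to $N$, because $f^*f_*\omega\to\omega$ is nonzero. By duality, $R^1f_*\omega$ modulo torsion agrees with $\omega_B$ in codimension one. The sheaf $R^2f_*\omega$ has finite support. Thus
\[ \tfrac{m}{12}\,c_2(X^+)\cdot f^*N=\chi(\omega\otimes f^*\OO_B(mN))\le-m\,K_B\cdot N+O(1). \]
Passing to the limit gives $K_B\cdot D_B<0$.

Pull $D_B$ back to a resolution of $B$. It is a $K$-negative nef class of square zero. By the cone theorem for surfaces, it is orthogonal to a $K$-negative extremal curve. After contracting $(-1)$-curves orthogonal to it, we find that it is proportional to the fibre of a ruling. So $D$ is proportional to a divisor with $h^0\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rays}]
Let $D$ span the ray. If $D$ is big, use Lemma \ref{poly}. If $D^3=0$ and $D^2\ne0$, use Proposition \ref{notextremal} and Lemma \ref{rational}. If $D^2=0$, use Proposition \ref{one}. In each case $D$ is a non-negative combination of semiample divisors, and by extremality it is a multiple of one of them.
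\end{proof}

\section{The cone theorem and finiteness}\label{sec5}

We first treat fibrations over curves with $c_2\cdot F>0$. The following numerical argument replaces any use of a Torelli theorem for the fibres.

\begin{proposition}\label{closed}
Let $f\colon X\to B$ be a fibration over a curve, whose fibre $F$ has $c_2\cdot F>0$. Then $\Nef(X)+\RR F$ is closed.
\end{proposition}

\begin{proof}
Note that $\chi(\OO_F)=c_2\cdot F/12\ge1$. Let $v$ be an $f$-nef class. We show that $v+aF$ is nef for some $a$.

If $v\cdot A\cdot F=0$, then $v$ is trivial on all curves in fibres. Such classes form a rational subspace, so consider a line bundle $M$ in it. On the generic fibre it is numerically trivial with $\chi>0$. Hence $M$ or $K_X-M$ has a section there, and $M$ is torsion there. A multiple of $M$ is thus a vertical divisor, and it is proportional to $F$ by Zariski's lemma on a surface section. So $v\in\RR F$.

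We may now assume that $v\cdot A\cdot F=1$. For $0<s\le1$, let $a(s)$ be the least number such that $L_s=v+sA+a(s)F$ is nef. Put $q(s)=(v+sA)^2\cdot F\ge v^2\cdot F+2s$.

Suppose that $L_s-bF$ is the class of an effective divisor $\Delta$. The multiplicities of $\Delta$ at the points of a general fibre are at most $(v+A)\cdot A\cdot F$. So there is $\epsilon>0$, independent of $s$ and $b$, such that the non-klt locus of $(X,\epsilon\Delta)$ is vertical. Lemma \ref{length} with $E=F$ gives $b\le6/\epsilon$. By Siu's inequality, therefore,
\begin{equation}\label{cube}
0\le L_s^3=(v+sA)^3+3a(s)q(s)\le18\,q(s)/\epsilon.
\end{equation}
If $v^2\cdot F>0$ or $v^3\ge0$, this bounds $a(s)$ above, and we are done.

It remains to exclude the case $v^2\cdot F=0$ and $w:=-v^3/6>0$. Apply Lemma \ref{dio} to $v$ and $Y=\{y\mid v\cdot F\cdot y=A\cdot F\cdot y=0\}$, with $\theta=1/8$ and with $\delta$ so small that $y^2\cdot F\ge-1$. We get line bundles $M\equiv tv+xA+y$, with $t\to\infty$ and with $u=tx\ge-1/8$ bounded. For $b\ge0$,
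\[ \chi(M+bF)\ge-wt^3-O(t^2)+b\,(u+\tfrac12). \]
For a fixed large $a_0$, the class $v+a_0F$ is nef and big on a general $S\in|A|$. By Lemma \ref{htwo}, $M+bF$ is therefore effective for some integer
\[ b=wt^3/(u+\tfrac12)+O(t^2). \]

On the other hand, put $s=(u+\frac14)/t^2$, so that $M\equiv tL_s-t\,a(s)F-A/(4t)+y$. We have $y\cdot L_s^2=O(1)$ by the choice of $Y$. By \eqref{cube}, $L_s^3=O(s)$ and $a(s)q(s)=2w+O(s)$. Hence
\[ 0\le(M+bF)\cdot L_s^2\le b\,q(s)-2wt+O(1). \]
As $q(s)=2s+O(s^2)$, this gives $b\ge(1-o(1))\,wt^3/(u+\frac14)$. The two estimates for $b$ are incompatible.
\end{proof}

For a contraction $f\colon X\to B$, consider the following statement.

\medskip\noindent $\mathrm{P}(f)$: \emph{there is a rational polyhedral cone $\Pi\subset\Nef(X)$ such that every rational ample class lies in $\Aut(X/B)\cdot\Pi+f^*N^1(B)$.}

\medskip If $f$ is birational, $\mathrm{P}(f)$ holds because $\Nef(X)$ is rational polyhedral near big classes. The next proof follows \cite{Ka97}.

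\begin{lemma}\label{mw}
$\mathrm{P}(f)$ holds if $B$ is a surface. It also holds if $B$ is a curve, the generic fibre is smooth, and $c_2\cdot F\le0$.
\end{lemma}

\begin{proof}
Let $X_\eta$ be the generic fibre, defined over $\mathbf K=k(B)$. In the first case it is a regular curve of genus one, which is smooth since $p>3$ \cite{PW22}. In the second case it is geometrically abelian or bielliptic. So $G=\Aut^0(X_\eta)$ is an abelian variety. For a line bundle $N$ put $\phi_N(a)=a^*N-N$. If $N$ is ample, $\phi_N\colon G\to\Pic^0(X_\eta)$ is an isogeny.

There are finitely many effective divisors $N_j$ on $X_\eta$ such that the $\Aut(X_\eta)$-translates of the cone they span cover the ample cone. This is clear for curves and bielliptic surfaces. Let $X_\eta$ be a torsor under an abelian surface $G$. The automorphisms of $G$ that are congruent to $1$ modulo the period lift to $X_\eta$. The assertion then follows from reduction theory for $\mathrm{End}_{\mathbf K}(G)$, as in \cite{PS12}. Here rational nef classes are effective over $\overline{\mathbf K}$, and hence over $\mathbf K$ by taking norms.

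Let $W$ be the quotient of $N^1(X)$ by the span of the vertical divisors. Each $\phi_{N_j}$ maps $G(\mathbf K)$ into a lattice in $W$. It therefore factors through the quotient $\Lambda$ of $G(\mathbf K)$ by the divisible group of points coming from the $\mathbf K/k$-trace. The group $\Lambda$ is finitely generated by the Lang--N\'eron theorem.

Let $L$ be a rational ample class. After applying an element of $\Aut(X_\eta)=\Bir(X/B)$, its image in $W$ has the form
\[ \textstyle\sum_j\lambda_j\bigl(N_j+\phi_{N_j}(b)\bigr),\qquad\lambda_j\ge0,\quad b\in\Lambda_\QQ. \]
A translation moves $b$ into a fixed parallelepiped with vertices $b_l\in G(\mathbf K)$. The image then lies in the cone spanned by the finitely many effective divisors $b_l^*N_j$. Also, the negative of a vertical prime divisor is effective modulo $f^*N^1(B)$.

Fix an ample divisor $H$ on $B$, and add a multiple of $f^*H$ to all generators. We obtain a cone $\Pi_0$ as in Lemma \ref{poly} with the following property: for every rational ample $L$, there are $g\in\Bir(X/B)$ and $m\ge0$ with $g^*(L+mf^*H)\in\Pi_0$.

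The map $g$ is an isomorphism in codimension one, and it is the ample model of this class. So one of the models $X_j$ of Lemma \ref{poly} (2) maps to the target of $g$ by a small birational morphism. This morphism is an isomorphism because $X$ is $\QQ$-factorial. Hence the maps $g$ lie in finitely many cosets $\Aut(X/B)\,g_j$. We take for $\Pi$ the sum of the cones $(g_j^{-1})^*\Pi_0\cap\Nef(X)$, which are rational polyhedral by Lemma \ref{poly} (1).
\end{proof}

\begin{lemma}\label{induct}
Assume that all nef classes on $X$ are semiample. Let $f\colon X\to B$ be a contraction with $\dim B\le1$ such that $\Nef(X)+f^*N^1(B)$ is closed. If $\mathrm{P}(g)$ holds for all contractions $g\colon X\to B'$ with $\dim B'>\dim B$, then $\mathrm{P}(f)$ holds.
\end{lemma}

\begin{proof}
Let $T$ be the image of $\Nef(X)$ in $V=N^1(X)/f^*N^1(B)$; it is a closed cone. Let $\xi$ be the linear form $A^2$ if $B$ is a point, and $A\cdot F$ if $B$ is a curve. It is positive on $T\setminus\{0\}$ by the Hodge index theorem. Every rational ample class has a translate whose image lies in the closed cone
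\[ \Xi=\{v\in T\mid\xi(\gamma v)\ge\xi(v)\text{ for all }\gamma\in\Aut(X/B)\}. \]
By compactness, it suffices to find a cone $\Pi$ for the rational ample classes $L$ whose images lie in $\Xi$ and tend to a given nonzero point of $\Xi$.

Represent this point by a nef class $D$. Adding a pullback from $B$, we may assume that $D$ is the pullback of an ample class by a contraction $g\colon X\to B'$ over $B$. Here $\dim B'>\dim B$. Let $\sigma_j$ be those integral generators of the cone in $\mathrm{P}(g)$ that are not pulled back from $B'$. We can write
\[ \gamma L=\sigma+g^*M,\qquad\sigma=\textstyle\sum a_j\sigma_j,\quad a_j\ge0,\quad\gamma\in\Aut(X/B'). \]

Let $\zeta$ be a sum of $g$-contracted curves that span $N_1(X/B')$. A nef class orthogonal to $\zeta$ is pulled back from $B'$, since it is semiample. Therefore $\zeta\cdot\gamma^{-1}\sigma_j\ge1$, and $\sum a_j\le\zeta\cdot L\to0$. As $L$ maps to $\Xi$ and $\gamma$ fixes $g^*M$, we have $\xi(\gamma^{-1}\sigma)\le\xi(\sigma)\to0$. So $\gamma^{-1}\sigma\to0$ and $g^*M=L-\gamma^{-1}\sigma\to D$ in $V$. Modulo $f^*N^1(B)$, the class $g^*M$ thus eventually lies in a fixed rational polyhedral subcone of $g^*\Nef(B')$. This subcone and the $\sigma_j$ span the required $\Pi$.
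\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
Every extremal ray of $\Nef(X)$ is semiample, by Lemma \ref{poly}, Theorem \ref{rays} and (H). Hence all nef classes are semiample. In particular, $\Nef(X)$ lies in $\mathrm{Eff}(X)$ and is spanned by its rational points.

We know $\mathrm{P}(f)$ when $\dim B\ge2$. Let $B$ be a curve. If $c_2\cdot F\le0$, then $\mathrm{P}(f)$ follows from (H) and Lemma \ref{mw}. If $c_2\cdot F>0$, it follows from Proposition \ref{closed} and Lemma \ref{induct}. Another application of Lemma \ref{induct} gives $\mathrm{P}(f)$ when $B$ is a point.

So the $\Aut(X)$-translates of a rational polyhedral subcone of $\Nef(X)$ contain all rational ample classes. By Looijenga's criterion \cite[Proposition-Definition 4.1 and Application 4.14]{Lo14}, this implies that the image of $\Aut(X)$ in $\mathrm{GL}(N^1(X))$ has a rational polyhedral fundamental domain in the cone spanned by the rational nef classes. That cone is $\Nef(X)$.
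\end{proof}

\begin{proof}[Proof of Corollary \ref{positive}]
Theorem \ref{cone} applies, so it suffices to show that $\Aut(X)$ has finite image in $\mathrm{GL}(N^1(X))$. If not, the orbit of $A$ is unbounded, while $A^3$ and $c_2\cdot A$ are constant on it. A limit ray of the orbit is then spanned by a nef class $D$ with $D^3=c_2\cdot D=0$, contrary to the hypothesis.
\end{proof}

\begin{corollary}\label{finite}
Under the hypotheses of Theorem \ref{cone}, the group $\Aut(X)/\Aut^0(X)$ is finitely presented, and $X$ has finitely many birational contractions and fibrations up to automorphisms.
\end{corollary}

\begin{proof}
The group acts on $N^1(X)$ with finite kernel. Its image has a rational polyhedral fundamental domain, so it is finitely presented \cite[Corollary 4.15]{Lo14}. Every contraction is equivalent to one defined by a class in the fundamental domain. Classes in the relative interior of the same face of that domain contract the same curves, and there are finitely many faces.
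\end{proof}

\end{document}
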